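# Long-time derivation of the kinetic wave equation in two dimensions and on generic tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the kinetic wave equation from the cubic Schrödinger equation in two regimes where the kinetic time had not been reached. The first is the two-dimensional square torus, for an interval of scaling laws. The second is almost every flat torus in dimension $d\ge3$, for kinetic times between $L^2$ and $L^d$, where $L$ is the size of the torus. In both regimes the derivation holds for the whole lifespan of the smooth kinetic solution. Long times are reached by analytic continuation in the coupling constant.

## 1. Introduction

Let $H$ be a positive definite $d\times d$ matrix. Write $p\cdot q=p^{\mathsf T}Hq$ and $|k|^2=k\cdot k$, and let $\Delta_H$ have symbol $-|k|^2$. On $\mathbb R^d/2\pi L\mathbb Z^d$ consider

$$i\partial_\tau u+\Delta_Hu=\pm\alpha|u|^2u,\qquad u=L^{-d/2}\sum_{k\in\mathbb Z_L^d}\hat u_ke^{ik^{\mathsf T}x},\qquad \hat u_k(0)=\sqrt{\rho_0(k)}\,\xi_k. \tag{NLS}$$

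Here $\mathbb Z_L^d=L^{-1}\mathbb Z^d$, and the $\xi_k$ are independent standard complex Gaussians. Put $\alpha=L^{-\gamma}$, and let $T=\alpha^{-2}$ be the kinetic time. The basic conjecture of wave turbulence is that, as $L\to\infty$, $\mathbb E|\hat u_k(tT)|^2$ approaches the solution of

$$\partial_t\rho=2Q(\rho,\rho,\rho)+2\rho\,Q(\rho,1,\rho)-4\rho\,Q(1,\rho,\rho),\qquad\rho(0)=\rho_0, \tag{KWE}$$

where

$$Q(f_1,f_2,f_3)(k)=2\pi\iint\delta(2p\cdot q)\,f_1(k+p)f_2(k+p+q)f_3(k+q)\,dp\,dq .$$

**Previous results.** After work of Lukkarinen–Spohn [LS] at equilibrium and of Buckmaster–Germain–Hani–Shatah [BGHS], Collot–Germain [CG1] and Deng–Hani [DH1] reached times $L^{-\varepsilon}T$ for all $d\ge2$, with $\gamma$ slightly above $1$. Deng and Hani then reached small multiples of $T$ [DH2, DH3], and finally the whole kinetic lifespan [DH4]. These last three papers require $d\ge3$ and $\gamma\le1$. To my knowledge, no result reaches even a small multiple of $T$ in either of the following cases.

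* *Dimension two.* This case is part of the conjecture as stated in [CG1].
* *Scaling laws $\gamma>1$.* The regime of [CG1] is $1<\gamma<2$. Exact resonances then dominate on the square torus, but $\gamma<d/2$ is expected to be admissible on generic tori [DH3]. For generic $H$, Collot and Germain [CG2] controlled the solution up to time $L^{-\varepsilon}T$ in this range. They posed the derivation of (KWE) for generic dispersion relations as an open question.

**Theorem.** *Assume one of the following:*

*(I) $d=2$, $H=\mathrm{Id}$ and $5/6<\gamma<1$;*

*(II) $d\ge3$, $1<\gamma<d/2$, and $H$ lies outside a Lebesgue-null set depending only on $d$ and $\gamma$.*

*Let $t_*<\infty$ be arbitrary, and let $\rho\in C([0,t_*];\mathcal S(\mathbb R^d))$ be a nonnegative solution of (KWE). Let $E_L$ be the event that (NLS) has a smooth solution on $[0,t_*T]$. Then $\mathbb P(E_L^c)=O(L^{-B})$ for every $B$, and for some $\theta>0$,*

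$$\sup_{0\le t\le t_*}\ \sup_{k\in\mathbb Z_L^d}\Big|\mathbb E\big[\mathbf 1_{E_L}|\hat u_k(tT)|^2\big]-\rho(t,k)\Big|\lesssim L^{-\theta}.$$

The range $\gamma\le5/6$ in dimension two is not covered.

**Method.** The perturbation series need not converge at time $t_*T$. In [DH4] this is overcome by re-expanding on many time layers. We instead multiply the nonlinearity by a complex parameter $z$. We show that, up to order $C\log L$, the two-point series agrees with a bounded holomorphic function on a fixed neighbourhood of $[0,1]^2$. A conformal change of variable then gives an approximate solution of arbitrary polynomial accuracy. Its stability follows from the same two-point estimate and the symplectic structure.

Several ingredients come from earlier work. Couples, skeletons, the cancellation in chains of bubbles, cutting, and counting by vertex removal are ideas of [DH2, DH3]. Dressed lines go back to Kraichnan [K] and Wyld [W], and conformal resummation is a classical device. All diagram estimates that we use are proved here.

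**Notation.** Constants may depend on $d,\gamma,H,\rho,t_*$, and $L$ is large. We write $X\lessapprox Y$ if $X\le C_\varepsilon L^\varepsilon Y$ for every $\varepsilon>0$. Set

$$g=T^{1/2}L^{-d},\qquad w=L^2/T,\qquad \Lambda=L^{1/(10d)},\qquad A=L^\delta .$$

In case (I), take $\delta=1-\gamma$, so that $w=A^2$ and $g^{-1}=LA$. In case (II), take $\delta>0$ small enough in terms of $d,\gamma$. In both cases $\delta<1/6$. Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$.

## 2. Arithmetic estimates

Define

$$K(s)=L^{-d}\,\#\{p\in\mathbb Z_L^d:\ |p|_\infty\le1,\ \operatorname{dist}_\infty(2sHp,2\pi L\mathbb Z^d)\le1\},\qquad\kappa(t)=TK(Tt).$$

Note that $K\ge L^{-d}$. Let $\psi$ have bounded derivatives and support of bounded diameter, located anywhere. Uniformly in $y$, with sums over $\mathbb Z_L^d$,

$$L^{-2d}\sum_p\Big|\sum_qe^{2isp\cdot q+iy^{\mathsf T}q}\psi(p,q)\Big|\lesssim K(s),\qquad \Big|\sum_ke^{is|k|^2+iy^{\mathsf T}k}\psi(k)\Big|\lesssim L^dK(s)^{1/2}. \tag{2.1}$$

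For the first bound, apply Poisson summation in $q$. By taking differences, at most $CL^dK(s)$ values of $p$ put $2sHp$ in a given unit cube modulo $2\pi L\mathbb Z^d$. The second bound follows from the first by squaring.

**Lemma 1.** *We have $K(s)\lesssim\langle s\rangle^{-d}$ for $|s|\le cL$, and $\int_{cL\le|s|\le CT}K\lessapprox A^{-2}$. Consequently*

$$\int_{|t|\le C}\kappa\lesssim1,\qquad\int_{|t|\le C}|t|\,\kappa(t)\,dt\lessapprox A^{-2}. \tag{2.2}$$

*Proof.* For $|s|\le cL$, only the lattice point $0$ can occur in the definition of $K$. This gives the first bound.

*Case (I).* Put $x=s/(\pi L^2)$. Then $K(s)\le L^{-2}\nu(x)^2$, where $\nu(x)$ counts integer pairs $(j,a)$ with $|j|\le L$ and $|jx-a|\le1/L$. We must bound $\int\nu^2$ over $c/L\le x\le C/w$.

Only $O(1)$ pairs have $a=0$. For the others we may assume $j,a\ge1$, and then $a\lesssim j/w$. If $(j',a')$ is also counted and $j'\le j$, then $|aj'-a'j|\le2$. This leaves $O(\gcd(a,j))$ choices of $(j',a')$. Hence

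$$\int\nu^2\lesssim\frac1w+\sum_{j\le L}\frac1{Lj}\sum_{1\le a\lesssim j/w}\gcd(a,j)\lesssim\frac{\log L}w .$$

*Case (II).* Choose $H$ uniformly in a small ball of positive definite matrices. For $p\neq0$, the vector $Hp$ has density $O(|p|^{-d})$, supported in a ball of radius $O(|p|)$. So for $|s|\ge cL$, all but $O(1)$ values of $p$ are counted in $K(s)$ with probability $O(L^{-d})$. The integral therefore has mean $O(TL^{-d})$.

Markov's inequality and Borel–Cantelli bound it by $(TL^{-d})^{1/2}$ for almost every $H$ and all large dyadic $L$. Enlarging the constants covers the intermediate values of $L$. ∎

In the next lemma, vectors lie in $\mathbb Z^d$ and have length $O(L\Lambda)$, and each variable is confined to a cube of side $O(L)$. A *window* is an interval $I$ of length $O(w)$. A set is *thin* if it has $\lessapprox g^{-1}A$ elements. In case (I), $p$ is *small* if $0<|p|\le w$. In case (II), no vector is small.

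**Lemma 2.**

*(a) A shell $\{y:|y-y_0|^2\in I\}$, with $2y_0\in\mathbb Z^d$, has $\lessapprox g^{-1}A^{-2}$ points.*

*(b) For $p\ne0$, the slab $\{q:p\cdot q\in I\}$ is thin. It has $\lessapprox g^{-1}A^{-1}$ points if $p$ is not small, and $\lessapprox g^{-1}A^{-2}$ points if $p$ lies outside a certain thin set $X_0$.*

*(c) There are $\lessapprox g^{-2}$ pairs of nonzero vectors $(p,q)$ with $p\cdot q\in I$. Let $(a,b)\ne(0,0)$ be integers with $|a|,|b|\le2$. Only $\lessapprox g^{-2}A^{-2}$ of these pairs have $ap+bq$ in a given thin set $X$.*

*Proof.* Majorizing $\mathbf 1_I$ by a Fejér kernel and using (2.1) and Lemma 1 gives the first bound in (c).

*Case (I).* By the divisor bound, a shell has $\lessapprox w$ points. Write $p'=p/\gcd(p)$. A slab meets $O(1+w/\gcd(p))$ lattice lines orthogonal to $p$, each with $O(1+L/|p'|)$ points. It therefore has

$$\lesssim w+L/|p'|+Lw/|p| \tag{2.3}$$

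points. Since $w^3\le L$, this proves (a) and (b), with $X_0=\{|p|\le wA\}\cup\{|p'|\le A\}$.

For (c), suppose first that $ab\ne0$. Fixing $ap+bq$ confines $ap-bq$ to a shell, so the count is $\lessapprox Lw^2\le L^2$. If $b=0$, sum (2.3) over $ap\in X$. The sum of $1/|p'|$ over a cube of side $O(L)$ is $O(L\log L)$, and $\sum_{ap\in X}1/|p|\lesssim|X|^{1/2}$. The result is $\lessapprox Lw^2+L^2+(Lw)^{3/2}\lesssim L^2=g^{-2}A^{-2}$. The case $a=0$ is symmetric.

*Case (II).* It suffices to show that all shells and slabs have $\lesssim g^{-1}L^{-c}$ points, and then to take $3\delta\le c$. For shells, (2.1) gives the bound $L^dT^{-1}\int_{|s|\lesssim T}K^{1/2}$. This suffices, by Cauchy–Schwarz and the proof of Lemma 1.

For slabs, taking differences reduces us to the convex body $\mathcal B=\{|q|\le CL,\ |p\cdot q|\le Cw\}$. Let its lattice points span a subspace $E$ of dimension $r$, and let $D$ be the covolume of $E\cap\mathbb Z^d$. Blichfeldt's classical bound says that these points number $O(\operatorname{vol}_r(\mathcal B\cap E)/D)$. For $r=d$ this is $O(L^{d+1}/T)$, which suffices because $\gamma>1$.

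Let $1\le r<d$, and suppose there are more than $M=L^dT^{-3/5}$ points. Then

$$D\lesssim L^r/M,\qquad|\pi_EHp|\lesssim L^{r-1}w/(MD).$$

For random $H$ as above, the second event has probability $\lesssim(L^{r-1}w/(MD|p|))^r$. By Schmidt's theorem [S], the number of rational subspaces with covolume at most $D$ is $O(D^d)$. Summing over $E$ gives $(L^{d-1}w/|p|)^rM^{-d}$. Summing over $0<|p|\lesssim L\Lambda$ then gives $\lesssim\Lambda^dT^{1-2d/5}\le L^{-3/10}$. Conclude by Borel–Cantelli as before. ∎

## 3. Diagrams

Put $a_k(t)=\exp\big(iTt(|k|^2\pm2\alpha L^{-d}\sum_l|\hat u_l|^2)\big)\hat u_k(Tt)$. The sign in (NLS) only changes the sign of $g$ below, so we take it to be $+$. By conservation of mass,

$$\partial_ta_k=-ig\sum_{p,q}\mathfrak e(p,q)\,e^{2iTtp\cdot q}\,a_{k+p}\bar a_{k+p+q}a_{k+q},\qquad\mathfrak e=1-\mathbf 1_{p=0}-\mathbf 1_{q=0}. \tag{3.1}$$

Multiply the right side by a real formal variable $z$. Let $\sum z^na^{(n)}$ be the formal solution with truncated datum $\chi(k/\Lambda^{1/5})\hat u_k(0)$. Denote the variance of this datum by $\rho_0^L$.

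**Couples.** By Wick's formula, $\sum z_1^nz_2^{n'}\,\mathbb E\,a_k^{(n)}\overline{a_k^{(n')}}$ is a sum over *couples*. A couple consists of two planar ternary trees, numbered $1$ and $2$, and a pairing of all $+$ leaves with $-$ leaves. The roots have signs $+$ and $-$, and the children of a $\pm$ node have signs $(\pm,\mp,\pm)$.

We regard a couple as a graph whose vertices are the branching nodes. A vertex is joined to its parent by a *response edge*, and two paired leaves form a *covariance edge*. The two external legs carry momentum $k$. We join them into one *root edge* and call the other edges *internal*.

A half-edge is incoming if it leads to a $+$ child, or to the parent of a $-$ vertex. Each vertex has two incoming and two outgoing half-edges, and momentum is conserved there. If one half-edge carries $l$, the two of opposite orientation carry $l+p$ and $l+q$, and the fourth carries $l+p+q$. A $\pm$ vertex $v$ in tree $j$ contributes

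$$\mp igz_j\,\mathfrak e(p,q)\,e^{iTt_v\Omega_v},\qquad\Omega_v=\sum_{\rm out}|k_e|^2-\sum_{\rm in}|k_e|^2\in\{\pm2p\cdot q\}.$$

Its time $t_v$ is integrated from $0$ to the time of its parent, or to $t$ for a root. A pair with its $+$ leaf in tree $i$ and its $-$ leaf in tree $j$ has weight $\nu_{ij}=\rho_0^L$. We will also allow other weights $\nu_{ij}$.

**Skeletons.** A *melon* is a pair of vertices joined by three internal edges. Deleting it and joining its two other edges gives another couple. Distinct melons are disjoint, and deleting one preserves the others. Repeated deletion therefore ends at a unique melon-free couple, the *skeleton*.

The couples with a given skeleton are obtained, each once, by inserting chains of melons into its edges and legs, then into the inner edges of those melons, and so on. Summing these insertions gives *dressed lines*:

* $R_i^\pm(t,s;k)$, for a response edge in tree $i$ from time $t$ to a $\pm$ child at time $s\le t$;
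* $G_{ij}(t,s;k)$, for a covariance edge whose $+$ leaf hangs at time $t$ in tree $i$ and whose $-$ leaf hangs at time $s$ in tree $j$.

The empty skeleton contributes $G_{12}(t,t)$. Define

$$Q_s^L(f_1,f_2,f_3)(k)=L^{-2d}\sum_{p,q}\mathfrak e^2e^{2isp\cdot q}f_1(k+p)f_2(k+p+q)f_3(k+q),\qquad k\in\mathbb R^d.$$

The recursive description of the insertions says that

$$\begin{aligned}R_i^\pm(t,s)&=1+\iint_{s<s'<t'<t}\Sigma_i^\pm(t',s')R_i^\pm(s',s)\,ds'dt',\\ G_{ij}(t,s)&=R_i^+(t,0)\,\nu_{ij}\,R_j^-(s,0)+\int_0^t\!\!\int_0^sR_i^+(t,t')\,\Xi_{ij}(t',s')\,R_j^-(s,s')\,ds'dt'.\end{aligned} \tag{3.2}$$

Here, with $G^+=G_{ii}(t,s)$, $G^-=G_{ii}(s,t)$ and $R^\pm=R_i^\pm(t,s)$,

$$\begin{aligned}\Sigma_i^\pm(t,s)&=z_i^2T\big[2Q^L_{\pm T(t-s)}(G^\pm,R^\mp,G^\pm)-4Q^L_{\pm T(t-s)}(R^\pm,G^\mp,G^\pm)\big],\\ \Xi_{ij}(t,s)&=2z_iz_jT\,Q^L_{T(t-s)}\big(G_{ij}(t,s),G_{ji}(s,t),G_{ij}(t,s)\big).\end{aligned}$$

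The kernel $\Sigma$ collects the melons containing a response edge, which has three possible positions with two pairings each. The kernel $\Xi$ collects the two melons made of covariance edges.

## 4. The dressed lines

Let $(\psi_j)_{j\in\mathbb Z^d}$ be a partition of unity by translates of a smooth bump. Set

$$\|f\|_W=\int\langle x\rangle|\hat f(x)|\,dx,\qquad\|f\|_{\mathcal A}=\sum_j\|\psi_jf\|_W,\qquad\|f\|_{\mathcal M}=\sup_j\|\psi_jf\|_W .$$

Then $\mathcal M$ is an algebra of bounded Lipschitz functions, and $\mathcal M\mathcal A\subset\mathcal A$.

The operator $Q_s^L$ maps $\mathcal A^3$ to $\mathcal A$ with norm $O(K(s))$. If one argument is only in $\mathcal M$, it maps into $\mathcal M$ with the same bound. To see this, localize the three inputs and the output; any three of the cubes determine the fourth up to $O(1)$ choices. Write each localized input as a superposition of functions $e^{ix^{\mathsf T}k}$ times a bump. For three such inputs, the output is $e^{i(x_1+x_2+x_3)^{\mathsf T}k}$ times a function whose derivatives are all $O(K(s))$, by (2.1). The terms with $\mathfrak e^2\ne1$ contribute $O(L^{-d})\lesssim K(s)$.

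The analogous integral operator $Q_s$ obeys the same bounds with $\langle s\rangle^{-d}$ in place of $K(s)$. Put $Q^\pm=\int_0^\infty Q_{\pm s}\,ds$, so that $Q=Q^++Q^-$.

**Proposition 3.** *There is $\eta>0$, independent of $L$, with the following property. Let $U\subset\mathbb C$ be the $\eta$-neighbourhood of $[0,1]$. For $z_1,z_2\in U$ and $\|\nu_{ij}-\rho_0\|_{\mathcal A}<\eta$, the system (3.2) has a solution on $[0,t_*]$. It is holomorphic in these parameters, with $R$ bounded in $\mathcal M$ and $G$ bounded in $\mathcal A$, uniformly in $L$. For $z_1=z_2=1$ and $\nu_{ij}=\rho_0^L$,*

$$\|G_{12}(t,t)-\rho(t)\|_{\mathcal A}\lesssim L^{-c}.$$

*Proof. Step 1: the kinetic limit.* Let $z_1,z_2\in[0,1]$ and $\nu_{ij}=\rho_0$. Define

$$\rho_i(t)=\rho(z_i^2t),\qquad\sigma_i^\pm=z_i^2\big[2Q^\pm(\rho_i,1,\rho_i)-4Q^\pm(1,\rho_i,\rho_i)\big],\qquad r_i^\pm(t,s)=\exp\int_s^t\sigma_i^\pm .$$

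Consider the equation

$$m(t)=r_i^+(t,0)\,\rho_0\,r_j^-(t,0)+2z_iz_j\int_0^tr_i^+(t,s)\,r_j^-(t,s)\,Q(m,\bar m,m)(s)\,ds. \tag{4.1}$$

For $i=j$, it is solved by $m_{ii}=\rho_i$, by (KWE). Since $Q$ integrates against a positive measure, Cauchy–Schwarz shows that the right side of (4.1) preserves the set $\{|m|^2\le\rho_i\rho_j\}$.

Moreover, $Q$ is bounded for the norm $\sup\langle k\rangle^{d+1}|f|$. Indeed, one input has momentum of size at least $|k|/3$, and its weight gives the decay of the output. The other two are integrated against a multiple of $|p|^{-1}dp$ times Lebesgue measure on $p^\perp$, and this integral is bounded.

Picard iteration in the invariant set therefore converges on all of $[0,t_*]$, to a solution $m_{ij}=\overline{m_{ji}}$. The operators $Q^\pm$ commute with translations. So Leibniz's rule and Gronwall's inequality bound every $k$-derivative of the iterates in the same norm. Thus $m_{ij}$ is bounded and Lipschitz in time with values in $\mathcal A$, uniformly in $z_1,z_2$.

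*Step 2: consistency.* Let $X^0$ consist of

$$R_i^\pm=r_i^\pm,\qquad G_{ij}(t,s)=r_i^+(t,t\wedge s)\,m_{ij}(t\wedge s)\,r_j^-(s,t\wedge s).$$

We claim that $X^0$ solves (3.2) up to $O(L^{-c})$. Let $S$ be a small power of $L$. Restricting the integrals to $T|t'-s'|\le S$ costs $\lessapprox S^{-1}+A^{-2}$. Setting $s'=t'$ in the lines and ignoring boundary layers then costs $O(S/T)$.

It remains to replace $Q_s^L$ by $Q_s$ for $|s|\le S$, on inputs that are now smooth. Localize $(p,q)$ near $(p_0,q_0)$ and apply Poisson summation. Up to $O(L^{-d})$, the difference and its $k$-derivatives are bounded by

$$S^C\sum_{(\mu,\mu')\ne0}\langle2sHq_0-2\pi L\mu\rangle^{-2d}\langle2sHp_0-2\pi L\mu'\rangle^{-2d}.$$

The integral of this over $|s|\le S$ is $O(S^{C+1}/L)$, uniformly in $p_0,q_0$. Indeed, the segment $s\mapsto2sHq_0$ passes $O(S|q_0|/L)$ nonzero lattice points, and spends time $O(1/|q_0|)$ near each. The same holds for $p_0$. The limiting equations are the definition of $r_i^\pm$ and (4.1), which proves the claim.

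*Step 3: stability.* In the second equation of (3.2), replace each explicit factor $R$ by the right side of the first equation. Write the resulting system as $X=\mathcal TX$. Let $|X|_t$ be the supremum of the norms over time arguments at most $t$. By (2.2), on bounded sets and uniformly in $L$,

$$|\mathcal TX-\mathcal TY|_t\le C\int_0^t|X-Y|_s\,ds .$$

Also, $\mathcal T$ is polynomial in the parameters, and uniformly Lipschitz in them. Within distance $\eta$ of the real parameters of Step 1, the iterates starting at $X^0$ therefore have increments $\lesssim(\eta+L^{-c})(Ct)^n/n!$. For small $\eta$ they stay bounded and converge to a holomorphic solution. These local solutions agree on overlaps, by Gronwall's inequality. The last assertion follows because $m_{12}=\rho$ when $z_1=z_2=1$. ∎

The Taylor series of this solution at $z_1=z_2=0$ is the formal series of Section 3, since both obey the same recursion.

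We also need to know how the lines depend on time. Extend them by zero outside their domains. For a Banach space $Y$, let $\mathcal W(Y)$ consist of the functions

$$F(t,s)=\int\mathbf 1\{t\in I_\omega,\ s\in I'_\omega,\ t-s\in I''_\omega\}\,f_\omega\,d\omega,$$

where $I_\omega,I_\omega',I_\omega''$ are intervals. The norm is the infimum of $\int\|f_\omega\|_Y\,d\omega$. Products of such indicators have the same form, so bounded multilinear maps act boundedly on these spaces. Translating, freezing or identifying time variables does not increase the norm.

**Lemma 4.** *The lines $R$ and $G$ are bounded in $\mathcal W(\mathcal M)$ and $\mathcal W(\mathcal A)$ respectively. In case (I), for $|p|\le w/L$, the function*

$$\Pi(t,s;l)=R_i^+(t,s;l)\,G_{ii}(s,t;l+p)-R_i^-(t,s;l+p)\,G_{ii}(t,s;l)$$

*has norm $\lessapprox A^{-2}$ in $\mathcal W(Y)$, where $\|f\|_Y=\sum_j\|\psi_jf\|_\infty$.*

*Proof.* Iterate the first equation of (3.2). The $n$-th term integrates $\Sigma(t_1,s_1)\cdots\Sigma(t_n,s_n)$ over $s<s_n<t_n<\dots<t_1<t$. It depends on $(t,s)$ only through $\mathbf 1_{t>t_1}\mathbf 1_{s<s_n}$, so its norm is at most $C^n/n!$. The bound on $G$ then follows from the second equation.

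Drop the index $i$. For $t\ge s$, differentiating (3.2) in $t$ and varying constants gives $G(t,s)=R^+(t,s)G(s,s)+E^+(t,s)$, where

$$E^+(t,s)=\int_s^tR^+(t,t')\int_0^s\big[\Sigma^+(t',s')G(s',s)+\Xi(t',s')R^-(s,s')\big]\,ds'dt' .$$

Substitute $t'=s+a$ and $s'=s-b$. For fixed $a,b$, the integrand has $\mathcal W(\mathcal A)$ norm $O(\kappa(a+b))$. So $\|E^+\|\lessapprox A^{-2}$, by (2.2). Likewise $G(s,t)=R^-(t,s)G(s,s)+E^-(t,s)$, with the same bound. Up to these errors,

$$\Pi=R^+(l)\,R^-(l+p)\,\big[G(s,s;l+p)-G(s,s;l)\big].$$

This has norm $O(|p|)=O(A^{-2})$. ∎

## 5. Nonempty skeletons are negligible

The *amplitude* of a skeleton is computed with the dressed lines, each multiplied by $\chi(k/10\Lambda)$.

**Proposition 5.** *Fix $C_*$ and let $N\le C_*\log L$. The sum of the amplitudes of all skeletons with between $1$ and $2N$ vertices is $O(L^{-c})$. This holds uniformly in $t$, $k$ and the parameters of Proposition 3, with $c$ independent of $C_*$.*

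Whenever we use the terminology of Lemma 2, momenta are multiplied by $L$.

### 5.1 Decomposition

**Ladders.** A *ladder* is a sequence of at least three disjoint pairs of vertices $(u_i,v_i)$, called *rungs*. Each pair is joined by two internal edges, and consecutive rungs are joined by internal edges $u_iu_{i+1}$ and $v_iv_{i+1}$, called *rails*.

Each vertex of a ladder lies on exactly one double internal edge, and a rung has at most two neighbouring rungs. A ladder cannot close up, since the graph is connected and contains the root edge. Hence maximal ladders are vertex-disjoint.

A ladder is *balanced* if the two rails between consecutive rungs have opposite orientations and equal momenta. By conservation, this holds at one position if and only if it holds at all positions.

Fix an integer $J$ with $2\delta J\ge d$. Split the sum over momenta according to which maximal ladders with at least $2J+3$ rungs are balanced, and call these ladders *long*. A long ladder consists of two end rungs, a *buffer* of $J$ rungs next to each end rung, and a *core*. The buffers and the core form its *interior*. Let $m\ge1$ be the number of vertices outside all interiors.

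**Low vertices.** At each of these $m$ vertices, write

$$\mathfrak e=\mathfrak e\,\mathbf 1_{p,q\text{ not small}}+\omega(p,q)+\omega(q,p),\qquad\omega(p,q)=\mathfrak e\,\mathbf 1_{p\text{ small}}\big(1-\tfrac12\mathbf 1_{q\text{ small}}\big),$$

and expand. A vertex carrying the first term is *ordinary*, and the others are *low*. Low vertices occur only in case (I).

A low vertex has two *ends*. Each end consists of an incoming and an outgoing half-edge whose momenta differ by the small vector, which we call the *transfer*. The end containing the edge to the parent is *upper*, and the other end is *lower*.

**Bubbles.** A *bubble* is a pair of internal edges joining the lower end of a low vertex $u$ to the upper end of a low vertex $v$. One of these is the response edge from $v$ to $u$, and the other is a covariance edge.

To *twist* the bubble, exchange the two children in the lower end of $u$, and also the two children in the lower end of $v$. This changes the sign of $v$ and interchanges the types of the two edges. The oriented graph, the phases, the weights $\omega$ and all other lines are unchanged.

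Twists commute. They also act freely, as one sees at a twisted bubble closest to a root. Summing over an orbit replaces the two lines of each bubble by $\pm\Pi$.

Call such an orbit sum a *term*. We shall prove that

$$|\text{term}|\le L^{-cm}\prod_{\text{long ladders}}\frac{C^r}{\lfloor r/2\rfloor!}, \tag{5.1}$$

where $r$ is the number of rungs in the core. There are at most $m$ long ladders. For given $m$ and given core lengths, there are at most $(Cm)^{Cm}\prod C^r$ terms. Since $m\le2C_*\log L$, summing (5.1) proves Proposition 5.

### 5.2 Reduction to counting

Localize each line with the $\psi_j$; for a bubble, localize $\Pi$. The sums over the cubes of covariance lines and bubbles converge, by the definitions of $\mathcal A$ and $Y$. A response edge has $O(1)$ possible cubes once the three edges below it are localized. So localization costs a constant per vertex.

Fix the transfers of the low vertices and the times of the core vertices. Expand each line not contained in a core, and each factor $\Pi$, by Lemma 4. The integrand in the remaining $O(m)$ times becomes $\prod e^{iTt_v\Omega_v}$ times $O(m)$ indicators of intervals in variables $t_v$ or $t_v-t_{v'}$.

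Mollify these indicators at scale $e^{-(\log L)^3}$. The error is negligible in (5.1), because the sum over momenta has only $L^{O(\log L)}$ terms. Each mollified indicator has a Fourier transform of $L^1$ norm $O((\log L)^3)$.

After Fourier expansion, with a smooth cutoff in each $t_v$, every time integral is a rapidly decaying function of $T\Omega_v-\lambda_v$. Here $\lambda_v$ is independent of the momenta. Split this function over unit intervals.

We may now assume that, outside the cores, each vertex has $p\cdot q$ in a prescribed window, and each vertex and edge carries a bounded weight. If there are $b$ bubbles, the reduction has produced a factor $L^{\varepsilon m}A^{-2b}$, besides a constant per vertex.

**Rungs.** Consider a rung $(u,v)$ of a balanced ladder, with rail momenta $k,k'$ on its two sides. Its vertices have opposite values of $\Omega$ and the same value of $\mathfrak e$. Let $f,f'$ be the localized lines on its double edge. Without the factor $\mathfrak e^2$, summing over their momenta gives the matrix

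$$Z_t(k,k')=g^2\sum_{l,l'}e^{iTt\Omega}f(l)f'(l'),\qquad t=t_u-t_v,$$

where $l,l'$ are subject to momentum conservation. Up to reflections and unimodular diagonal factors, $Z_t$ is convolution with $g^2(fe^{\pm iTt|\cdot|^2})*(f'e^{\pm iTt|\cdot|^2})$. For $f,f'$ bounded in $W$, (2.1) and Plancherel's theorem give

$$\|Z_t\|_{\ell^2\to\ell^2}\lesssim\kappa(t),\qquad\|Z_t\|_{\ell^1\to\ell^2}\lesssim L^{-d/2}\,TK(Tt)^{1/2}. \tag{5.2}$$

By Schur's test, restoring $\mathfrak e^2$ changes the first norm by $O(g^2L^d)\lesssim\kappa(t)$.

**Cores.** A core with $r$ rungs is thus a matrix of $\ell^2$ operator norm at most $C^r\prod\kappa(t_{u_i}-t_{v_i})$. The ancestors of a middle vertex pass through at least $\lfloor r/2\rfloor$ rungs before leaving the core, and their times are ordered. Integrate one time in each rung using (2.2), and then use this ordering. The time integral of the norm is at most $C^r/\lfloor r/2\rfloor!$.

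**Buffers.** The matrix of a buffer rung is dominated entrywise by a nonnegative matrix

$$M=C\int_{-1}^1(1-|t|)\,e^{-i\lambda t}Z_t\,dt,$$

formed with smooth bumps $f,f'\ge0$. By (2.1) and (2.2), $M$ is bounded on $\ell^1$. Splitting the integral at $T|t|=cL$ and using (5.2) gives

$$\|Mx\|_2\lessapprox L^{-d/2}\|x\|_1+A^{-2}\|x\|_2 .$$

The same holds for the transpose. By the choice of $J$, a buffer maps $\ell^1$ to $\ell^2$ with norm $\lessapprox L^{-d/2}$.

Hence, for fixed momenta at its two sides, the interior of a long ladder has weight $\lessapprox L^{-d}$ times the norm of its core. The core norms account for the product in (5.1).

**Pieces.** Delete the interior of each long ladder. On each side, join the two loose rails into one edge and put a *mark* on it. Replace each low vertex by its two ends, also regarded as marks. Finally, mark the root edge.

A mark is thus a point on an edge across which the momentum jumps by a fixed amount, namely zero or a transfer. Call the connected components *pieces*. All their vertices are ordinary. An edge with no mark is an internal edge of the original skeleton.

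### 5.3 Counting in one piece

**Lemma 6.** *Consider a piece with $n\ge1$ vertices and $\mu$ marks. Fix the jumps, and fix the momentum at one mark. The number of admissible assignments of momenta is at most*

$$(C_\varepsilon L^\varepsilon)^n\,g^{-n}A^{-\Gamma},\qquad\text{where }\ \Gamma\ge\max(0,\,cn-\mu).$$

*One can also take $\Gamma\ge2$ if $\mu=1$, or if $\mu=2$ and the piece does not contain the root edge.*

*Proof.* **The algorithm.** We delete edges as their momenta become known, starting with the edge $e_*$ that carries the chosen mark. A bridge of the remaining graph is determined by conservation, so we delete bridges at once. Call the components that still have edges *blocks*. In a block every degree is at least $2$, and some degree is less than $4$.

A *step* chooses a vertex $u$ of a block, sums over the unknown momenta at $u$, and deletes those edges. We take $u$ of degree $2$ if possible (a 2-step), and otherwise of degree $3$ (a 3-step). The new blocks are the *children* of the old one, so the steps form a forest.

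These steps lower the cycle rank by $1$ and $2$ respectively, and the initial rank is $n$. Their numbers therefore satisfy $n_2+2n_3=n$. By Lemma 2, a 2-step has $\lessapprox g^{-1}A^{-1}$ choices and a 3-step has $\lessapprox g^{-2}$ choices. Here we use that, at an ordinary vertex, $p=0$ forces $q=0$.

Call a 3-step *good* if the earlier choices confine some combination $ap+bq$, as in Lemma 2(c), to a thin set. This holds in particular if they confine one of the three new momenta to a thin set. A good step gains $A^{-2}$. We may thus take $\Gamma=n_2+2\,\#\{\text{good steps}\}$.

**Structure of a step.** A block has no bridges. Hence, unless $u$ carries only a loop, removing $u$ leaves the block connected. Its tree of bridges, together with the edges from $u$, is then a path in a 2-step and a subdivided tripod in a 3-step.

Every node of this tree loses two edges, except the centre of a tripod, which loses three. The initial deletion of $e_*$ also gives a path. So each new block has at most three new vertices of degree $2$. If it has any, it receives a 2-step. Therefore at most $3n_2$ vertices ever have degree $2$ in a block.

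Exactly $n-n_2-n_3=n_3$ vertices are never chosen. Each of them either had degree $2$, or was by itself the centre of a tripod. Thus in all but $3n_2$ of the 3-steps the centre is a single vertex $v$. Call these *theta steps*.

In a theta step without children, $u$ and $v$ are joined by three edges. One of these is marked, since skeletons have no melons. There are at most $\mu-1$ such steps. So the forest has $O(n_2+\mu)$ leaves, and hence $O(n_2+\mu)$ branch points.

In a theta step with one child, $u$ and $v$ are joined by two edges, and each sends one rail into the child. Call it a *rung step* if these four edges are unmarked. All but $O(n_2+\mu)$ steps are rung steps, and they form $O(n_2+\mu)$ chains in the forest. When a 3-step follows a rung step, we choose its vertex at the end of the rail from $u$.

**Gains along a chain.** Call a rung step *balanced* if its two new rails have opposite orientations and equal momenta. Equivalently, the same holds for the two known half-edges at $u$ and $v$. Split the count into at most $2^n$ cases according to which steps are balanced.

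An unbalanced step is good. Indeed, let $l,l'$ be the new rail momenta, and add the window conditions at $u$ and $v$. For equal orientations, $l+l'$ is known and $|l|^2+|l'|^2$ lies in a window, so $l$ lies in a shell. For opposite orientations, $l-l'\ne0$ is known and $|l|^2-|l'|^2$ lies in a window, so $l$ lies in a slab.

Now suppose a rung step $(u,v)$ is followed by a balanced rung step $(u',v')$. The known edge at $v'$ is either the rail from $v$, or was known before the step at $u$. In the latter case, balance prescribes the momentum on $uu'$, so the step at $u$ is good.

Consequently, $2J+3$ consecutive rung steps with no good step would form a balanced ladder of the original skeleton. This is impossible, since the interiors of long ladders were deleted. Hence $n\lesssim n_2+\mu+\#\{\text{good steps}\}$, which proves the first assertion.

**Pieces with few marks.** Assume the hypothesis of the last assertion. If $n_2\ge2$, there is nothing to prove.

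Suppose $n_2=1$. By Lemma 2, the 2-step gains $A^{-2}$ unless its known half-edges $e,e'$ have opposite orientations and their momenta differ by a nonzero $p_*\in X_0$. Consider these remaining assignments. Regard $p_*$ as an affine function on the solutions of the conservation laws with $e_*$ fixed.

Suppose first that this function is constant. Its linear part then vanishes on all circulations that vanish on $e_*$. It also vanishes on the constant circulation, and hence on all circulations. Treating marks as bivalent vertices, this means that $e,e'$ form a loop or an edge cut. Then $p_*$ is zero or the total jump on one side of the cut. Since $\mu\le2$, $p_*$ is zero or small, which is excluded.

So the function is not constant, and it first becomes determined at an earlier 3-step. At that step $p_*=ap+bq+{}$a known vector, with $(a,b)\neq(0,0)$. Evaluating on simple cycles shows that $a,b$ are integers of size at most $2$. The condition $p_*\in X_0$ makes this step good.

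Suppose $n_2=0$. Then all steps are theta steps. This forces $\mu=2$, and the forest is a path ending in a triple edge that carries the second mark. If the jump there is nonzero, treat the two halves of the marked edge as rails. The last step is then unbalanced, hence good.

If that jump is zero, so is the other, and both marks come from long ladders. Each successive block lacks exactly two half-edges, which must be those at $u$ and $v$. The piece is therefore a string of rungs joined by rails. If both marks came from the same ladder, the skeleton would be disconnected from its root edge. If they came from two ladders, these would not be maximal. So this case does not occur. ∎

### 5.4 Proof of (5.1)

The pieces are the nodes of a connected graph whose $e$ *links* are the low vertices and the long ladders. Choose a spanning tree rooted at the piece containing the root edge. Let $\beta$ be the number of links outside this tree.

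By conservation, the transfers on these $\beta$ links determine all transfers. A low vertex outside the tree costs $O(gw^2)=O(A^3/L)$, including the sum over its transfer. A ladder outside the tree costs $\lessapprox L^{-d}\le A^3/L$.

Now sum over the pieces from the root outwards. Entering a piece through a ladder requires $O(L^d)$ choices of momentum, which are paid for by the ladder's weight. Entering through a low vertex costs $g$ times the size of a slab, which is $\lessapprox A$.

Apart from $L^{\varepsilon m}$ and the cores, the term is therefore bounded by

$$X=A^{\ell-2b-\sum\Gamma}\,(A^3/L)^\beta .$$

Here $\ell$ is the number of low vertices in the tree, and $\Gamma=0$ for a piece without vertices.

Consider the non-root pieces. A piece with one mark must be attached by a ladder, since transfers are nonzero. A piece without vertices that has a ladder mark also contains two ends from the adjacent end rung. So a piece with at most two marks gains $A^{-2}$ by Lemma 6, unless it consists only of two ends. If these are one upper and one lower end, the piece is a bubble and again gains $A^{-2}$.

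To count the remaining exceptions, cut the skeleton only at its low vertices. Every non-root component contains a lower end, as one sees by following parent edges. The number of lower ends exceeds the number of these components by the cycle rank of this coarser graph, which is at most $\beta$. So no non-root piece consists of two upper ends, and at most $\beta$ consist of two lower ends.

Let $m_1,m_2,m_2',m_3$ count the non-root pieces with, respectively, one mark, two marks and a gain, two marks and no gain, and at least three marks. Then

$$m_2'\le\beta,\qquad m_3\le m_1+2\beta,\qquad\ell\le m_2+m_2'+m_3,\qquad e\le2m_1+m_2+4\beta,$$

where the second inequality comes from summing degrees. It follows that

$$X\le A^{-m_1-m_2}(A^6/L)^\beta\le L^{-ce}.$$

If $e=0$, Lemma 6 gives $X\le A^{-2}$. So in all cases $X\le L^{-c(e+1)}$.

On the other hand, there are $2e+1$ marks and at least $m-e$ ordinary vertices. The first assertion of Lemma 6 therefore gives $X\le L^{-cm+C(e+1)}$. A weighted geometric mean of the two bounds gives $X\le L^{-c'm}$. Taking $\varepsilon$ small proves (5.1), and with it Proposition 5. ∎

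## 6. Proof of the theorem

Fix a large $B$, and let $N=\lfloor C_*\log L\rfloor$, with $C_*$ chosen last. The exponents $C$ below may depend on $B$, but not on $C_*$. Let $P_{\le M}$ denote the projection to $|k|\le M$. Let $h^d$ be $\ell^2(\mathbb Z_L^d)$ with weight $\langle k\rangle^d$. The nonlinearity in (3.1) is bounded on $h^d$ with norm at most $L^C$.

### 6.1 Resummation

Let $F(z_1,z_2)$ be $G_{12}(t,t;k)$ plus the sum in Proposition 5. It is holomorphic and uniformly bounded on $U^2$. For $\nu_{ij}=\rho_0^L$ we have $F(1,1)=\rho(t,k)+O(L^{-c})$.

For $n,n'\le N$, the coefficient of $z_1^nz_2^{n'}$ in $F$ is exactly $\mathbb E\,a_k^{(n)}\overline{a_k^{(n')}}$. The cutoff on the lines does not affect these coefficients, because all momenta involved are at most $\Lambda^{1/4}$.

Let $\varphi$ map the unit disc conformally onto $U$, with $\varphi(0)=0$ and $\varphi'(0)>0$. Its Taylor coefficients $\varphi_j$ are real and bounded, and $\varphi(\zeta_*)=1$ for some $\zeta_*\in(0,1)$. Define $b^{(n)}$ and the approximate solution $a^N$ by

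$$\sum_n\varphi(\zeta)^na^{(n)}=\sum_n\zeta^nb^{(n)},\qquad a^N=\sum_{n\le N}\zeta_*^n\,b^{(n)} .$$

Cauchy's inequalities for $F(\varphi(\zeta),\varphi(\zeta'))$ give

$$\mathbb E|b_k^{(n)}|^2\lesssim1\quad(n\le N),\qquad\mathbb E|a_k^N(t)|^2=\rho(t,k)+O(L^{-c}+\zeta_*^N). \tag{6.1}$$

Let $Db^{(n)}$ be the real-linear derivative of $b^{(n)}$ with respect to the initial datum $x$. Take $\nu_{12}=\nu_{21}=\rho_0^L+\lambda\chi(\cdot/4\Lambda)$, with $|\lambda|\le c\Lambda^{-d}$. By Wick's formula, the $\lambda$-derivative at $0$ of the coefficient of $\zeta^n\zeta'^n$ is

$$\sum_l\chi(l/4\Lambda)\ \mathbb E\Big[|\partial_{x_l}b_k^{(n)}|^2+|\partial_{\bar x_l}b_k^{(n)}|^2\Big].$$

Again the cutoff on the lines plays no role. Cauchy's inequality in $\lambda$ gives

$$\mathbb E\|Db^{(n)}P_{\le4\Lambda}\|_{HS}^2\le L^C\qquad(n\le N). \tag{6.2}$$

### 6.2 Pathwise bounds

Discard the event that $|\xi_k|>\log L$ for some $|k|\le\Lambda$. Consider $b_k^{(n)}$ and the entries of $Db^{(n)}P_{\le4\Lambda}$ as functions of $\tau=Tt$. By the tree formula, they extend holomorphically to the $\Lambda^{-2}$-neighbourhood of $[0,t_*T]$, with the crude bound $e^{(\log L)^3}$.

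On intervals of length $\Lambda^{-2}/2$, they therefore agree with polynomials of degree $\lceil(\log L)^4\rceil$, up to errors smaller than any power of $L$. Nikolskii's inequality for polynomials converts $L^2$ bounds in time into uniform bounds, at a cost $L^C$. So by (6.1), (6.2) and Markov's inequality, outside an event of probability $O(L^{-B})$,

$$\sup_{n\le N}\ \sup_t\big(\|b^{(n)}\|_{h^d}+\|Db^{(n)}P_{\le4\Lambda}\|\big)\le L^C. \tag{6.3}$$

Write $\vartheta$ for any quantity of the form $\zeta_*^NL^C$. By the choice of $C_*$, it can be made smaller than any prescribed power of $L$.

The series $\sum\zeta^nb^{(n)}$ formally solves (3.1) with coupling $\varphi(\zeta)$, and $\sum\varphi_j\zeta_*^j=1$. When $a^N$ is inserted into (3.1), all terms of total degree at most $N$ therefore cancel. By (6.3), $a^N$ solves (3.1) up to $O(\vartheta)$ in $h^d$.

Let $v(\tau,x)$ have Fourier coefficients $e^{-i\tau|k|^2}a_k^N(\tau/T)$. With brackets denoting the spatial mean,

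$$i\partial_\tau v+\Delta_Hv=\alpha\big(|v|^2-2[|v|^2]\big)v+O(\vartheta). \tag{6.4}$$

The frequencies of $v$ are at most $\Lambda^{1/4}$, so the polynomial approximation above holds for $v$ on intervals of length $\Lambda^{-1/2}/2$. The inequalities of Markov and Bernstein for polynomials give, in space-time supremum norms,

$$\|\partial_\tau^jv\|_\infty\lesssim_j\Lambda^j(1+\|v\|_\infty),\qquad\|\Delta_Hv\|_\infty\lesssim\Lambda\|v\|_\infty .$$

Mass is conserved up to $O(\vartheta)$, so $[|v|^2]\lesssim(\log L)^2$. Evaluating (6.4) at a maximum of $|v|$ now gives

$$\alpha\|v\|_\infty^2\lesssim\Lambda. \tag{6.5}$$

### 6.3 Linear stability

In Fourier variables, the linearization at $v$ is

$$i\partial_\tau f=(|k|^2+V)f+S\bar f. \tag{6.6}$$

Here $V$ is Hermitian and $S$ is symmetric. Both change $|k|$ by $O(\Lambda^{1/4})$. By (6.5), their $j$-th time derivatives have norm $O(\Lambda^{j+1})$.

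**Lemma 7.** *The propagator of (6.6) between any two times in $[0,t_*T]$ has norm at most $L^C$ on $h^d$.*

*Proof. Low frequencies.* For a real-linear map $M$ with real transpose $M^{\mathsf T}$, put $M^\dagger=-iM^{\mathsf T}i$. The series $\sum\zeta^nDb^{(n)}$ is formally symplectic, so its $\dagger$ is its formal inverse. Its coefficients of order at most $N$ change $|k|$ by at most $\Lambda^{1/4}$.

Let $\mathcal J=e^{-i\tau|k|^2}\sum_{n\le N}\zeta_*^nDb^{(n)}$. Cancelling the terms of degree at most $N$ and using (6.3), we obtain, for any solution $f$ of (6.6),

$$P_{\le3\Lambda}\,\mathcal J\mathcal J^\dagger=P_{\le3\Lambda}+O(\vartheta),\qquad\partial_\tau\big(P_{\le7\Lambda/2}\,\mathcal J^\dagger f\big)=O(\vartheta\|f\|_2).$$

Hence

$$\sup_\tau\|P_{\le3\Lambda}f\|_2\le L^C\|f(0)\|_2+\vartheta\sup_\tau\|f\|_2. \tag{6.7}$$

*High frequencies.* We remove $S$ by a normal form. For a matrix $X$, define

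$$(\mathcal IX)_{kl}=\mathbf 1_{|k|,|l|>\Lambda}\,\frac{X_{kl}}{|k|^2+|l|^2}.$$

Writing $(|k|^2+|l|^2)^{-1}=\int_0^\infty e^{-s|k|^2}e^{-s|l|^2}ds$ shows that $\|\mathcal IX\|\le\Lambda^{-2}\|X\|$. Starting from $Z_0=0$, put

$$Z_{j+1}=\mathcal I\big(S+i\partial_\tau Z_j-VZ_j-Z_j\bar V+Z_j\bar SZ_j\big).$$

These matrices are symmetric and change $|k|$ by $O_j(\Lambda^{1/4})$. By induction, $\|\partial_\tau^m(Z_{j+1}-Z_j)\|\lesssim_{j,m}\Lambda^{m-j-1}$.

Take $Z=Z_j$ for a sufficiently large fixed $j$, and write $h=|k|^2+V$. Then $\|Z\|\lesssim\Lambda^{-1}$. The remainder

$$\mathcal R=S+i\partial_\tau Z-hZ-Z\bar h+Z\bar SZ$$

is the sum of a matrix of norm $O(T^{-1})$ and a matrix of norm $O(\Lambda)$ supported in $|k|,|l|\le2\Lambda$.

Put $y=f+Z\bar f$, $M=1-Z\bar Z$ and $h_1=h-Z\bar S$. A direct computation gives

$$i\partial_\tau y=h_1y+\mathcal R\bar f,\qquad i\partial_\tau M=h_1M-Mh_1^*-\mathcal R\bar Z+Z\bar{\mathcal R}.$$

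The quantity $\langle y,M^{-1}y\rangle$ is comparable to $\|f\|_2^2$, and the terms with $h_1$ cancel in its derivative. Expanding $M^{-1}$ in a Neumann series, we get

$$|\partial_\tau\langle y,M^{-1}y\rangle|\lesssim\|\mathcal R^*M^{-1}y\|_2\|f\|_2\lesssim\Lambda\|P_{\le3\Lambda}f\|_2\|f\|_2+T^{-1}\|f\|_2^2 .$$

Gronwall's inequality and (6.7) give $\sup_\tau\|f\|_2\le L^C\|f(0)\|_2$.

The propagator from time $0$ is symplectic, so its inverse has the same norm. This gives the $\ell^2$ bound between any two times. Finally, the commutators of $\langle k\rangle^s$ with $V$ and $S$ have order $s-1$ and norm at most $L^C$. Induction on $s$ gives the bound on $h^d$. ∎

### 6.4 Conclusion

Since $\rho_0$ is Schwartz, $\|a(0)-a^N(0)\|_{h^d}\le\vartheta$ outside an event of probability $O(L^{-B})$. Duhamel's formula and Lemma 7 show that $Y=\sup_t\|a-a^N\|_{h^d}$ satisfies

$$Y\le L^C(\vartheta+Y^2+Y^3)$$

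on any interval of existence in $[0,t_*]$. For $C_*$ large, a continuity argument gives $Y\le L^{-1}$ on all of $[0,t_*]$. This holds on an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\lesssim L^{-B}$. The $h^d$ bound propagates smoothness, so $\mathcal G\subset E_L$.

It remains to control the contribution of $\mathcal G^c$ to the expectation. Let $N_1\le N$ be the least integer with $\zeta_*^{N_1}\le L^{-1}$; it does not depend on $B$. By (6.1), $\|a_k^N-a_k^{N_1}\|_{L^2(\mathbb P)}\lesssim L^{-1}$.

The variable $a_k^{N_1}$ is a polynomial of degree at most $2N_1+1$ in Gaussians. Hypercontractivity gives $\|a_k^{N_1}\|_{L^4(\mathbb P)}\lesssim3^{N_1}\le L^{C_1}$, with $C_1$ independent of $B$. Conservation of mass gives $\|\mathbf 1_{E_L}a_k\|_{L^4(\mathbb P)}\lesssim L^{d/2}$. Therefore, for $B$ large,

$$\|\mathbf 1_{E_L}a_k-a_k^{N_1}\|_{L^2(\mathbb P)}\lesssim L^{-1}+L^{-B/4}\big(L^{C_1}+L^{d/2}\big)\lesssim L^{-1}.$$

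Since $|a_k(t)|=|\hat u_k(tT)|$, the theorem follows from (6.1). ∎
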